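\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}

\title[Condensation in hyperbolic space]{Condensation of Lennard-Jones type gases in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a classical gas in the hyperbolic space of dimension $n\ge2$, interacting through a pair potential with a repulsive core and an integrable attractive tail. The attraction may be arbitrarily weak and of arbitrarily short range. We prove that every such gas has a phase transition: at each sufficiently low temperature, a dilute and a condensed isometry-invariant Gibbs measure coexist on a whole interval of chemical potentials. This applies in particular to the truncated $12$--$6$ Lennard-Jones potential and to all square-well potentials in dimension three, however close to zero the curvature is. We also show that, along suitable sequences of closed hyperbolic manifolds, the limiting pressure has a singularity strictly inside the disc of convergence of the Mayer series. Both results come from an energy gap: some periodic configuration has a binding energy per particle that exceeds that of every finite cluster by a fixed amount.
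\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $X$ be the hyperbolic space of dimension $n\ge2$ and curvature $-1$, with distance $d$ and isometry group $G$. Let $\varphi:(0,+\infty)\to\R\cup\{+\infty\}$ be an upper semi-continuous pair potential. We assume throughout that $\varphi$ is of \emph{Lennard-Jones type}, in the following sense:
\begin{itemize}
\item[(P1)] There are $\alpha>n$ and $a\in(0,1/2]$ such that $\varphi(r)\ge ar^{-\alpha}$ for $r\le 2a$.
\item[(P2)] There are $0<r_0<r_1$ such that $\varphi\le0$ on $(r_0,+\infty)$ and $\varphi(r_1)<0$.
\item[(P3)] We have $\varphi\ge-\psi$ for some bounded non-increasing $\psi:\R\to[0,+\infty)$ with $\int_0^\infty\psi(r)e^{(n-1)r}dr<+\infty$.
\end{itemize}
The energy of a finite set $\xi\subset X$ and the stability constant of $\varphi$ are
\[
H(\xi)=\sum_{\{x,y\}\subset\xi}\varphi(d(x,y)),\qquad\qquad B=\sup_{\xi\neq\emptyset}\frac{-H(\xi)}{|\xi|}.
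\]
Thus $B$ is the supremum of the binding energy per particle of finite clusters.

A gas with such an interaction is expected to condense at low temperature. Proving a phase transition for a realistic pair potential in the continuum is an old problem of statistical mechanics (\cite{Ruelle-69}, \cite{Simon}). In Euclidean space the classical results concern specially designed interactions, such as the Widom--Rowlinson mixture \cite{Ruelle-71} and Kac potentials with a four-body repulsion \cite{LMP}. Lennard-Jones liquids on the hyperbolic plane have been studied numerically as models of glasses \cite{STV}. The closest rigorous result that we know of is due to Bowen, Michelen and Perkins \cite{BMP}: hard discs in the hyperbolic plane have several Gibbs measures at high activity, for an unbounded open set of radii. Their proof uses explicit optimal packings and other facts that are special to dimension two. On graphs, Jonasson and Steif \cite{Jonasson-Steif} showed that non-amenability allows the two phases of the Ising model to coexist in a non-zero field.

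This leaves several questions. Does a gas with an attractive potential condense in $X$? Does it do so in dimension three, and when the particles are small compared with the radius of curvature? Can this be decided without knowing the ground states? The last point is the obstacle to a Peierls argument. For the Ising model the two competing ground states are given in advance, whereas here only one of them, the vacuum, is known.

We give a positive answer to these questions, for every $n\ge2$ and every potential of Lennard-Jones type. There is $\delta>0$ such that, for each chemical potential in $[-B-\delta,-B)$ and each sufficiently low temperature, there are two $G$-invariant Gibbs measures. One has exponentially small density and the other has density bounded below (Theorem \ref{main} and Corollary \ref{coexistence}). The transition is also visible in the pressure of closed hyperbolic manifolds (Theorem \ref{pressure}). No ground state is identified. Instead we take an unknown, almost optimal finite cluster and show that a fixed proportion of its particles can each be bonded to a mirror image of the cluster. Repeating this produces an infinite tree of clusters, which we deform slightly and close up inside a compact manifold. The argument relies on negative curvature and gives nothing in Euclidean space (Remark \ref{euclid}).

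Section \ref{Preliminaries} fixes the notation. Section \ref{Results} contains the statements and Section \ref{Proofs} the proofs. The three theorems from the literature on which the proofs mainly depend are stated in Appendix A.

\section{Preliminaries}\label{Preliminaries}

\subsection{Hyperbolic manifolds}\label{sub-manifolds}
Fix a point $o\in X$. We write $D(x,r)$ for an open ball, $D_r=D(o,r)$ and $v(r)=\vol(D_r)$. A closed hyperbolic manifold is a quotient $M=\Gamma\backslash X$, where $\Gamma$ is a torsion-free cocompact lattice in $G$. Its injectivity radius is denoted by $\inj(M)$. Since $\Gamma$ is residually finite, $M$ has finite covers of arbitrarily large injectivity radius.

The letter $Y$ stands for $X$ or for a closed hyperbolic manifold with $\inj(Y)\ge1$. Its distance is $d_Y$, and $H_Y$ is defined like $H$ with $d_Y$ in place of $d$. Lifting $Y$ to a Dirichlet domain shows that, for each $x\in Y$ and each Borel function $f\ge0$,
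\begin{equation}\label{dirichlet}
\int_Y f(d_Y(x,y))\,dy\le\int_X f(d(o,y))\,dy .
\end{equation}
Unless otherwise indicated, $c$ and $C$ are positive constants that depend only on $n$ and $\varphi$ and may change from line to line.

\subsection{Gibbs measures}\label{sub-gibbs}
The inverse temperature is $\beta>0$, the chemical potential is $\mu\in\R$ and the activity is $z=e^{\beta\mu}$. For a bounded Borel set $\Lambda\subset Y$, let $\lambda_\Lambda=\sum_{m\ge0}\frac1{m!}dx_1\cdots dx_m$ be the Lebesgue--Poisson measure on the finite subsets of $\Lambda$. Given a Borel function $h:\Lambda\to\R\cup\{+\infty\}$ that is bounded below, let $\gamma_\Lambda^h$ be the probability measure proportional to
\begin{equation}\label{kernel}
z^{|\xi|}\exp\Big(-\beta H_Y(\xi)-\beta\sum_{x\in\xi}h(x)\Big)\,\lambda_\Lambda(d\xi).
\end{equation}
The total mass of (\ref{kernel}) is finite by Lemma \ref{superstable} below, and it is at least $1$ because of the empty set. When $h=0$ we denote this mass by $Z_\Lambda(z)$.

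Let $P$ be a probability measure on the locally finite subsets $\omega$ of $X$. It has \emph{intensity at most $K$} if $\E|\omega\cap\Lambda|\le K\vol(\Lambda)$ for all Borel sets $\Lambda$. It is a \emph{Gibbs measure} for $(\beta,\mu)$ if this holds for some finite $K$ and if, for each bounded Borel set $\Lambda$, the conditional law of $\omega\cap\Lambda$ given $\omega\setminus\Lambda$ is $\gamma_\Lambda^h$ with
\begin{equation}\label{field}
h(x)=\sum_{y\in\omega\setminus\Lambda}\varphi(d(x,y)).
\end{equation}
By (P3), this function is almost surely well defined and bounded below on $\Lambda$. If $P$ is $G$-invariant, its density and its energy per unit volume are
\[
\rho(P)=\frac{\E|\omega\cap D_a|}{v(a)},\qquad
e(P)=\frac1{2v(a)}\,\E\sum_{x\in\omega\cap D_a}\ \sum_{y\in\omega\setminus\{x\}}\varphi(d(x,y)),
\]
whenever the second expectation exists. A sequence $(P_j)$ \emph{converges locally} to $P$ if $\int F\,dP_j\to\int F\,dP$ for every bounded measurable $F$ that depends only on the configuration in some ball.

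Each closed hyperbolic manifold $M=\Gamma\backslash X$ gives a $G$-invariant measure $P_M$, as follows. Let $\xi\subset M$ have law $\gamma_M^0$. Independently, choose $\Gamma g$ according to the invariant probability measure on $\Gamma\backslash G$, and let $\pi:X\to M$ be the covering map $x\mapsto\Gamma gx$. Then $P_M$ is the law of $\pi^{-1}(\xi)$, and $\rho(P_M)=\E|\xi|/\vol(M)$.

\subsection{The Mayer series}\label{sub-mayer}
For $x_1,\dots,x_m\in Y$ put
\[
U_m(x_1,\dots,x_m)=\sum_{\mathcal G}\prod_{\{i,j\}\in\mathcal G}\big(e^{-\beta\varphi(d_Y(x_i,x_j))}-1\big),
\]
where $\mathcal G$ runs over the connected graphs on $\{1,\dots,m\}$. Put also
\[
I(\beta)=\int_X\big(1-e^{-\beta|\varphi(d(o,y))|}\big)dy .
\]
By (P1)--(P3) we have $0<I(\beta)\le C(1+\beta)$.

Suppose that $H_Y(\xi)\ge-B_Y|\xi|$ for all finite $\xi\subset Y$, and put $z_Y=e^{-\beta B_Y-1}/I(\beta)$. Theorem \ref{PY} of Appendix A, Cayley's formula and (\ref{dirichlet}) give
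\[
\int_{Y^{m-1}}|U_m(x,x_2,\dots,x_m)|\,dx_2\cdots dx_m\le m^{m-2}e^{\beta B_Ym}I(\beta)^{m-1}.
\]
Since $m^{m-1}\le e^{m-1}m!$, it follows that for all $t>0$,
\begin{equation}\label{mayer-bound}
m\,\frac{t^m}{m!}\int_{Y^{m-1}}|U_m(x,x_2,\dots,x_m)|\,dx_2\cdots dx_m\le te^{\beta B_Y}\Big(\frac t{z_Y}\Big)^{m-1}.
\end{equation}
Hence the usual identity (\cite{Ruelle-69}, Chapter 4)
\begin{equation}\label{mayer}
\log\int\prod_{x\in\xi}\zeta(x)\,e^{-\beta H_Y(\xi)}\lambda_\Lambda(d\xi)=\sum_{m\ge1}\frac1{m!}\int_{\Lambda^m}U_m\prod_{i=1}^m\zeta(x_i)\,dx_i
\end{equation}
holds, with absolute convergence, for every Borel function $\zeta\ge0$ with $\sup\zeta<z_Y$.

For $Y=X$ we take $B_Y=B$ and write $z_*=e^{-\beta B-1}/I(\beta)$. The \emph{Mayer series}
\[
p_0(z)=\sum_{m\ge1}b_mz^m,\qquad b_m=\frac1{m!}\int_{X^{m-1}}U_m(o,x_2,\dots,x_m)\,dx_2\cdots dx_m,
\]
converges for $|z|<z_*$.

\section{Results}\label{Results}

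The first theorem describes the two phases.

\begin{theorem}\label{main}
Let $n\ge2$ and let $\varphi$ be of Lennard-Jones type. Then $0<B<+\infty$, and the following statements hold.
\begin{itemize}
\item[a)] If $e^{\beta\mu}\le z_*/4$, there is a $G$-invariant Gibbs measure $P^{\rm gas}$ for $(\beta,\mu)$ with
\[
\rho(P^{\rm gas})\le6\,e^{\beta(\mu+B)}.
\]
\item[b)] There are $\delta,\rho_*,\beta_0>0$ such that, for all $\beta\ge\beta_0$ and $\mu\in[-B-\delta,-B]$, there is a $G$-invariant Gibbs measure $P^{\rm cond}$ for $(\beta,\mu)$ with
\[
\rho(P^{\rm cond})\ge\rho_*\qquad\text{and}\qquad e(P^{\rm cond})<-B\,\rho(P^{\rm cond}).
\]
\item[c)] For each $\mu>-B$ there is $\rho_\mu>0$ such that, for all large $\beta$, every $G$-invariant Gibbs measure for $(\beta,\mu)$ has density at least $\rho_\mu$.
\end{itemize}
\end{theorem}

By a) and c), at low temperature the gas survives exactly up to the chemical potential $-B$. By b), the condensed phase is already present at $-B-\delta$. The second theorem shows that the pressure detects the condensed phase at an activity where the Mayer series is still convergent.

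\begin{theorem}\label{pressure}
Let $n$, $\varphi$ and $\delta$ be as in Theorem \ref{main}. There is a closed hyperbolic $n$-manifold $M$ such that the following holds for all large $\beta$. Let $(M_j)$ be any sequence of finite covers of $M$ with $\inj(M_j)\to+\infty$. After passing to a subsequence, the limit
\[
p(z)=\lim_j\frac{\log Z_{M_j}(z)}{\vol(M_j)}
\]
exists for all $z>0$. For each such subsequence there is $z_c$ with $0<z_c\le e^{-\beta(B+\delta)}\le z_*/4$ such that:
\begin{itemize}
\item[$1)$] $p=p_0$ on $(0,z_c]$;
\item[$2)$] $p$ is not real analytic at $z_c$;
\item[$3)$] the distance from $z_c$ to the set of complex zeros of $Z_{M_j}$ tends to zero.
\end{itemize}
\end{theorem}

\begin{corollary}\label{coexistence}
Let $0<\delta'<\delta$. For all large $\beta$ and all $\mu\in[-B-\delta,-B-\delta']$, there are two $G$-invariant Gibbs measures for $(\beta,\mu)$ with different densities. If moreover $\varphi$ vanishes on $[R,+\infty)$, then with positive $P^{\rm cond}$-probability the graph joining particles at distance less than $R$ has an infinite component.
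\end{corollary}

\begin{remark}\label{euclid}
In $\R^n$ a periodic configuration can be cut into large finite pieces at a negligible cost per particle, so its binding energy per particle is at most $B$. The gap $\delta$ therefore has no Euclidean counterpart. Our constants depend on the size of the particles relative to the radius of curvature, and we claim no uniformity in the flat limit.
\end{remark}

\begin{remark}
The gas branch $p_0$ of the pressure continues analytically through $z_c$, and the supersaturated gas remains a Gibbs measure beyond $z_c$. This contrasts with the low temperature Ising model on $\Z^n$, whose pressure has no analytic continuation through the coexistence point \cite{Isakov}. We do not determine whether the derivative of $p$ jumps at $z_c$. Hard spheres do not satisfy (P2), so our results and those of \cite{BMP} concern disjoint classes of potentials.
\end{remark}

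Part a) of Theorem \ref{main} is a routine consequence of the tree-graph inequality of Procacci and Yuhjtman. What matters is that this inequality has the factor $e^{\beta B}$ in place of the classical $e^{2\beta B}$. The role of the value $\mu=-B$ at low temperature is familiar in Euclidean space \cite{Jansen}. The new step is the energy gap of Lemmas \ref{mirrors} and \ref{gap}, from which part b) and Theorem \ref{pressure} follow. It combines a volume bound of Benjamini and Eldan, Bowen's method of perturbing a free group into a lattice \cite{Bowen}, and a separability theorem of Bergeron, Haglund and Wise.

\begin{example}
Let $\epsilon,\sigma>0$ and $R>\sigma$. The following potentials are of Lennard-Jones type.
\begin{itemize}
\item For $2\le n\le11$, the truncated $12$--$6$ potential, equal to $4\epsilon\big((\sigma/r)^{12}-(\sigma/r)^6\big)$ for $r<R$ and to $0$ for $r\ge R$. Some modification of the tail is needed, because $r^{-6}$ is not integrable at infinity in $X$.
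\item For $n=2,3$, the untruncated $12$--$6$ potential evaluated at the chordal distance $2\sinh(r/2)$.
\item For all $n\ge2$, the square well, equal to $+\infty$ on $(0,\sigma]$, to $-\epsilon$ on $(\sigma,R)$ and to $0$ on $[R,+\infty)$.
\end{itemize}
Changing the curvature amounts to rescaling $\sigma$ and $R$. The results therefore hold for these potentials at every constant negative curvature.
\end{example}

\section{Proofs}\label{Proofs}

Put $q=1+\alpha/n$, so that $q>2$. For a finite set $\xi\subset Y$ and $x\in Y$ put $N_\xi(x)=|\xi\cap D(x,a)|$, so that $\int_YN_\xi=v(a)|\xi|$. The first two lemmas adapt standard Euclidean arguments (\cite{Ruelle-69}, \cite{Georgii}).

\begin{lemma}\label{superstable}
There are $c_0,C_0>0$, depending only on $n$ and $\varphi$, such that for every $Y$ and every finite $\xi\subset Y$,
\begin{equation}\label{ss}
H_Y(\xi)\ge c_0\int_YN_\xi^q-C_0|\xi| .
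\end{equation}
In particular $0<B\le C_0$. Moreover, there are finite numbers $\theta_L$, $L\ge0$, independent of $Y$ and $\xi$ and tending to zero as $L\to+\infty$, such that
\begin{equation}\label{tail}
\sum_{\substack{y,y'\in\xi\\ d_Y(y,y')\ge L}}\psi(d_Y(y,y'))\le\theta_L\int_YN_\xi^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $x\in D(y,a)$ and $x'\in D(y',a)$, then $\psi(d_Y(y,y'))\le\psi(d_Y(x,x')-2a)$. Averaging over $x$ and $x'$ bounds the left side of (\ref{tail}) by
\[
\frac1{v(a)^2}\iint_{d_Y(x,x')\ge L-2a}N_\xi(x)N_\xi(x')\,\psi(d_Y(x,x')-2a)\,dx\,dx'.
\]
Now (\ref{tail}) follows from $2N_\xi(x)N_\xi(x')\le N_\xi(x)^2+N_\xi(x')^2$, (\ref{dirichlet}) and (P3).

Consider $k\ge2$ points in a ball of radius $a$. The ball can be partitioned into at most $k/2$ sets of diameter at most $Ck^{-1/n}$, and at least $k/2$ pairs of points lie in a common set. Hence the sum of $d_Y^{-\alpha}$ over all the pairs is at least $ck^q$. For every $k\ge0$ this sum is at least $c(k^q-k)$. A given pair lies in $D(x,a)$ only for $x$ in a set of volume at most $v(a)$, and only if its distance is less than $2a$. Integrating over $x$, and using $\varphi(r)\ge ar^{-\alpha}1_{r\le2a}-\psi(r)$ together with (\ref{tail}) for $L=0$, we get
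\[
H_Y(\xi)\ge c\int_YN_\xi^q-C\int_YN_\xi^2-C|\xi| .
\]
Since $q>2$, there is $C'$ with $Ck^2\le\frac c2k^q+C'k$ for all integers $k\ge0$. This gives (\ref{ss}). Finally $B\ge-\varphi(r_1)/2>0$.
\end{proof}

\begin{lemma}\label{limits}
Fix $(\beta,\mu)$. Let either $P_j=\gamma^0_{D_j}$ for all $j$, or $P_j=P_{M_j}$ for all $j$ with $\inj(M_j)\to+\infty$. If all the $P_j$ have intensity at most $K$, then a subsequence converges locally to a Gibbs measure of intensity at most $K$.
\end{lemma}

\begin{proof}
In both cases $\omega=\pi^{-1}(\xi)$, where $\xi$ is a finite Gibbs configuration; in the first case $\pi$ is the identity. Fix a Borel set $\Lambda\subset D_R$, and for $L\ge0$ put
\[
W_L(\omega)=\sum_{y\in\omega\setminus D_L}\psi(d(o,y)-R),\qquad w_L=K\int_{X\setminus D_L}\psi(d(o,y)-R)\,dy .
\]
By (P3), $w_0$ is finite and $w_L\to0$. Under any law of intensity at most $K$ we have $\E W_L\le w_L$.

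Let $L>R+r_0$, and take $j$ so large that $j>L$ in the first case and $\inj(M_j)>2L$ in the second. Then $\pi$ maps $D_L$ isometrically onto a ball. Given $\pi$ and $\xi\setminus\pi(\Lambda)$, the law of $\omega\cap\Lambda$ is $\gamma_\Lambda^{h'}$, where $h'$ is the field created by $\xi\setminus\pi(\Lambda)$. Put
\[
h_L(x)=\sum_{y\in\omega\cap(D_L\setminus\Lambda)}\varphi(d(x,y)),\qquad x\in\Lambda.
\]
Each point of $\xi\setminus\pi(D_L)$ is at distance more than $r_0$ from $\pi(\Lambda)$. Each point of $\xi$ has a lift whose distance to $o$ equals its own distance to $\pi(o)$. Therefore
\begin{equation}\label{fields}
h'\ge-W_0,\qquad h_L-W_L\le h'\le h_L\qquad\text{on }\Lambda .
\end{equation}

If $h'\ge-T$, the density of $\gamma_\Lambda^{h'}$ with respect to $\lambda_\Lambda$ is at most $u_T(\eta)=(ze^{\beta(B+T)})^{|\eta|}$, which is integrable. Hence, for every measurable set $\mathcal E$ and every $T>0$,
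\[
P_j(\omega\cap\Lambda\in\mathcal E)\le\frac{w_0}T+\int_{\mathcal E}u_T\,d\lambda_\Lambda .
\]
For large $j$ the laws of $\omega\cap\Lambda$ thus have uniformly integrable densities. By the Dunford--Pettis theorem, a diagonal argument and Kolmogorov's extension theorem, a subsequence converges locally to some $P$. Its intensity is at most $K$.

Suppose that two fields satisfy $h'\ge-T$ and $h''-\varepsilon\le h'\le h''$. Comparing the weights (\ref{kernel}), whose total masses are at least $1$, gives
\begin{equation}\label{tv}
\|\gamma_\Lambda^{h'}-\gamma_\Lambda^{h''}\|\le2\beta\varepsilon\int|\eta|\,u_T(\eta)\,\lambda_\Lambda(d\eta)
\end{equation}
in total variation. Let $F$ be bounded, measurable and local, and put
\[
F_L(\omega)=\int F\big(\eta\cup(\omega\setminus\Lambda)\big)\,\gamma_\Lambda^{h_L}(d\eta).
\]
This function is also bounded and local. By (\ref{fields}), (\ref{tv}) and Markov's inequality,
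\[
\lim_{L\to+\infty}\limsup_j\Big|\int(F-F_L)\,dP_j\Big|=0,
\]
so $\int F\,dP=\lim_L\int F_L\,dP$. Under $P$, the field $h$ of (\ref{field}) also satisfies (\ref{fields}). Hence $F_L$ converges in $P$-probability to the same expression with $h$ in place of $h_L$. This shows that $P$ is a Gibbs measure.
\end{proof}

By (P2) and upper semi-continuity, we can fix $\kappa,\tau>0$ such that
\begin{equation}\label{well}
r_1-3\tau>r_0,\qquad \varphi\le-\kappa\ \text{ on }[r_1-3\tau,r_1+3\tau].
\end{equation}
Put $s=r_1/2-\tau$. Then $2s>r_0$.

\begin{lemma}\label{mirrors}
There is $c_1>0$, depending only on $n$ and $\varphi$, with the following property. Let $A\subset X$ be finite and non-empty with $H(A)\le0$. Then there are an integer $k\ge c_1|A|$, points $a_1,\dots,a_k\in A$, pairwise disjoint closed half-spaces $S_1,\dots,S_k$ and reflections $\sigma_1,\dots,\sigma_k\in G$ such that, writing $Q_i$ for the closure of $X\setminus S_i$:
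\begin{itemize}
\item[$(i)$] $d(A,S_i)\ge s$;
\item[$(ii)$] $d(Q_i,\sigma_iQ_i)=2\tau$;
\item[$(iii)$] $r_1\le d(a_i,\sigma_ia_i)\le r_1+2\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Seen from a point at distance $s$ from it, a half-space lies in a cone of half-angle $\pi/2-\vartheta$ around the perpendicular direction, where $\vartheta\in(0,\pi/2)$ depends only on $s$. (This half-angle is the angle of parallelism.) Fix $\ell>2\tau$ such that $\cosh(\ell-2\tau)>2/\sin^2\vartheta$.

By (\ref{ss}) we have $\int N_A^2\le\int N_A^q\le(C_0/c_0)|A|$. Let $A'\subset A$, and let $A''$ be a maximal subset of $A'$ with mutual distances at least $\ell$. The set $\{N_{A'}>0\}$ is covered by the balls of radius $\ell+a$ centred in $A''$. The Cauchy--Schwarz inequality gives $(v(a)|A'|)^2\le v(\ell+a)|A''|\int N_A^2$, whence
\begin{equation}\label{separated}
|A''|\ge c\,|A'|^2/|A| .
\end{equation}

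Let $\mathcal C$ be the convex hull of $A$, and let $A_0$ be the set of $x\in A$ such that $D(x,\tau)\not\subset\mathcal C$. The extreme points of $\mathcal C$ belong to $A_0$, so $\mathcal C$ is also the convex hull of $A_0$. By Theorem \ref{BE}, $\vol(\mathcal C)\le C|A_0|$. Apply (\ref{separated}) to $A'=A\setminus A_0$. The balls of radius $\tau$ centred in $A''$ are disjoint and contained in $\mathcal C$, so
\[
|A\setminus A_0|^2\le C\,|A|\,|A_0| .
\]
It follows that $|A_0|\ge c|A|$. Now apply (\ref{separated}) to $A'=A_0$. We obtain $k\ge c_1|A|$ points $a_1,\dots,a_k\in A_0$ with mutual distances at least $\ell$.

Choose $x_i\in\partial\mathcal C$ with $d(a_i,x_i)<\tau$. Choose a supporting hyperplane of $\mathcal C$ at $x_i$, and a geodesic ray that leaves $x_i$ orthogonally to it on a side not meeting $\mathcal C$. Let $S_i$ be the closed half-space that does not contain $x_i$ and whose boundary meets the ray orthogonally at distance $s$ from $x_i$. Let $\sigma_i$ be the reflection in the hyperplane that meets the ray orthogonally at distance $s+\tau=r_1/2$. The distance between two hyperplanes orthogonal to a geodesic is attained along that geodesic. This gives $(i)$ and $(ii)$. It also shows that the distance from $a_i$ to the mirror of $\sigma_i$ lies in $[r_1/2,r_1/2+\tau]$, which is $(iii)$.

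Suppose that $y\in S_i\cap S_j$ with $i\ne j$. At $x_i$, the direction of $y$ makes an angle at most $\pi/2-\vartheta$ with the $i$-th ray, and the direction of $x_j\in\mathcal C$ makes an angle at least $\pi/2$ with it. So the triangle $x_ix_jy$ has an angle $\vartheta_i\ge\vartheta$ at $x_i$, and likewise an angle $\vartheta_j\ge\vartheta$ at $x_j$. The triangle is therefore non-degenerate, and $\vartheta_i,\vartheta_j\in[\vartheta,\pi-\vartheta]$. If $\vartheta_y$ is its third angle, the law of cosines for angles gives
\[
\cosh d(x_i,x_j)=\frac{\cos\vartheta_i\cos\vartheta_j+\cos\vartheta_y}{\sin\vartheta_i\sin\vartheta_j}\le\frac2{\sin^2\vartheta}.
\]
This contradicts $d(x_i,x_j)\ge\ell-2\tau$.
\end{proof}

\begin{lemma}\label{gap}
There are $\delta,\varepsilon>0$, a closed hyperbolic manifold $M$ with $\inj(M)\ge1>\varepsilon$, and a finite non-empty set $\xi_0\subset M$ with the following property. Let $M'\to M$ be a finite cover and let $\xi'$ be the preimage of $\xi_0$. Then the balls $D(x,\varepsilon)$, $x\in\xi'$, are disjoint, and every set $\xi$ consisting of one point from each of them satisfies
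\[
H_{M'}(\xi)\le-(B+2\delta)|\xi| .
\]
\end{lemma}

\begin{proof}
Put $\delta=\min\{B,\kappa c_1/8\}$, and choose a finite non-empty set $A\subset X$ with $H(A)\le-(B-\delta)|A|\le0$. Apply Lemma \ref{mirrors} to $A$. Then
\begin{equation}\label{gain}
H(A)-\tfrac12\kappa k\le-(B+3\delta)|A| .
\end{equation}
Being at positive distance is an open condition on a pair of half-spaces, and the distance is continuous on such pairs. Hence there is a neighbourhood $U$ of the identity in $G$ such that, for each $i$ and each $t\in U\sigma_iU^{-1}$,
\begin{equation}\label{near}
d(Q_i,tQ_i)\ge\tau,\qquad |d(a_i,ta_i)-r_1|\le3\tau .
\end{equation}
In particular $tQ_i\subset S_i$. Let $\Gamma$ be the lattice of Theorem \ref{BHW}.

\medskip
\noindent\emph{Step 1: a finite graph in $\Gamma\backslash G$.} This step follows the method of \cite{Bowen}. Partition the compact space $\Gamma\backslash G$ into finitely many Borel sets $E_b$ with $E_b\subset y_bU$ for some $y_b\in\Gamma\backslash G$. Let $m(b)$ be the invariant measure of $E_b$, and let $m_i(b,b')$ be that of $E_b\sigma_i\cap E_{b'}$. Right multiplication by $\sigma_i$ is a measure-preserving involution, so
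\[
m_i(b,b')=m_i(b',b),\qquad\sum_{b'}m_i(b,b')=m(b),
\]
and $m_i(b,b')=0$ whenever $E_b\sigma_i\cap E_{b'}=\emptyset$. This is a homogeneous linear system with integer coefficients which has a non-zero non-negative solution. It therefore has a non-zero solution in non-negative even integers, which we denote by the same letters.

Take a finite set $V$ with $m(b)$ elements of type $b$, and put $y_w=y_b$ if $w$ has type $b$. For each $i$, choose a perfect matching of $V$ in which $m_i(b,b')$ elements of type $b$ are matched with elements of type $b'$. Regard its pairs as edges of colour $i$. If $w$ and $w'$ are joined by an edge of colour $i$, then $y_{w'}=y_wt$ for some $t\in U\sigma_iU^{-1}$. Label the edge from $w$ to $w'$ by such a $t$, and the reverse edge by $t^{-1}$, which lies in the same set. We keep one connected component of this graph.

\medskip
\noindent\emph{Step 2: a tree of clusters.} Let $\mathcal T$ be the universal cover of the graph. It is a tree with one edge of each colour at each vertex. Since it has no cycles, there is a map $u\mapsto g_u$ from its vertices to $G$ with two properties: $g_{u'}=g_ut$ when the edge from $u$ to $u'$ has label $t$, and $\Gamma g_u=y_w$ when $u$ lies over $w$. We claim that
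\begin{equation}\label{pingpong}
d(g_uA,g_{u'}A)\ge2s+\tau\,d_{\mathcal T}(u,u')\qquad\text{for }u\ne u'.
\end{equation}
Let $t_1,\dots,t_m$ and $i_1,\dots,i_m$ be the labels and colours along the path from $u$ to $u'$. Put
\[
S^{(l)}=t_1\cdots t_{l-1}S_{i_l},\qquad Q^{(l)}=t_1\cdots t_lQ_{i_l}.
\]
Consecutive colours differ, so $S_{i_{l+1}}\subset Q_{i_l}$. Together with (\ref{near}), this gives
\[
S^{(1)}\supset Q^{(1)}\supset S^{(2)}\supset\dots\supset Q^{(m)},\qquad d(X\setminus S^{(l)},Q^{(l)})\ge\tau .
\]
By Lemma \ref{mirrors}$(i)$, the set $A$ is at distance at least $s$ from $S^{(1)}$, and $t_1\cdots t_mA$ is at distance at least $s$ from $X\setminus Q^{(m)}$. A path from $A$ to $t_1\cdots t_mA$ enters these nested half-spaces in order, so its length is at least $2s+m\tau$. This proves (\ref{pingpong}).

Call the sets $g_uA$ \emph{clusters}, and let $\Omega$ be their union. When $u$ and $u'$ are joined by an edge of colour $i$, call $\{g_ua_i,g_{u'}a_i\}$ a \emph{bond}. Distinct clusters are at distance more than $r_0$ from each other. Each cluster meets $k$ bonds, and each bond has energy at most $-\kappa$ by (\ref{well}) and (\ref{near}).

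\medskip
\noindent\emph{Step 3: closing up.} If $f$ is a deck transformation of $\mathcal T$, then $u\mapsto g_{fu}$ satisfies the same recursion as $u\mapsto g_u$. Hence $g_{fu}=\chi(f)g_u$ with $\chi(f)$ independent of $u$, and $\chi(f)\in\Gamma$ because $\Gamma g_{fu}=\Gamma g_u$. The map $\chi$ is a homomorphism; let $\Delta\subset\Gamma$ be its image. The deck group acts freely and cocompactly on $\mathcal T$. By (\ref{pingpong}), $\chi$ is injective and the orbit maps of $\Delta$ are quasi-isometric embeddings, so $\Delta$ is convex cocompact. Moreover $\Omega=\Delta\Omega_0$ for some finite set $\Omega_0$.

The set $\Phi=\{\gamma\in\Gamma\setminus\Delta:d(\gamma\Omega_0,\Omega_0)\le r_0\}$ is finite. By Theorem \ref{BHW}, some subgroup $\Gamma_1$ of finite index in $\Gamma$ contains $\Delta$ and is disjoint from $\Phi$. Let $\gamma\in\Gamma_1\setminus\Delta$. Since $\Delta\gamma\Delta\subset\Gamma_1\setminus\Delta$, every point of $\gamma\Omega$ is at distance more than $r_0$ from every point of $\Omega$. Thus the periodic set $\Gamma_1\Omega$ is again a union of clusters congruent to $A$, at mutual distances more than $r_0$, each meeting $k$ bonds.

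Fix $L$ larger than both $r_1+3\tau$ and the diameter of $A$. Let $M$ be a finite cover of $\Gamma_1\backslash X$ with $\inj(M)>L+1$, and let $\xi_0$ be the image of $\Gamma_1\Omega$ in $M$. Put $\varphi^L=\varphi\,1_{(0,L)}$. Pairs of points of $\xi_0$ at distance less than $L$ correspond bijectively to $\pi_1(M)$-orbits of such pairs in $\Gamma_1\Omega$. Each bond joins two clusters, and every other pair of points from different clusters has non-positive energy. By (\ref{gain}),
\begin{equation}\label{periodic}
\sum_{\{x,y\}\subset\xi_0}\varphi^L(d_M(x,y))\le\frac{|\xi_0|}{|A|}\Big(H(A)-\tfrac12\kappa k\Big)\le-(B+3\delta)|\xi_0| .
\end{equation}

\medskip
\noindent\emph{Step 4: perturbations and covers.} As $L>r_0$, the function $\varphi^L$ is upper semi-continuous and $\varphi\le\varphi^L$. The functions $\varphi_\varepsilon(r)=\sup_{|r'-r|\le2\varepsilon}\varphi^L(r')$ therefore decrease to $\varphi^L$ as $\varepsilon\to0$. By (\ref{periodic}), we can choose $\varepsilon<1/2$ such that the balls $D(x,\varepsilon)$, $x\in\xi_0$, have disjoint closures and
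\[
\sum_{\{x,y\}\subset\xi_0}\varphi_\varepsilon(d_M(x,y))\le-(B+2\delta)|\xi_0| .
\]
The range of $\varphi_\varepsilon$ is less than $\inj(M)$. Replacing $(M,\xi_0)$ by $(M',\xi')$ thus multiplies both sides by the degree of the cover. The resulting left side is an upper bound for $H_{M'}(\xi)$.
\end{proof}

\begin{lemma}\label{lower}
Let $\delta$ and $M$ be as in Lemma \ref{gap}. There are $c_2,\beta_0>0$ such that, for every finite cover $M'$ of $M$, every $\beta\ge\beta_0$ and every $\mu\ge-B-\delta$,
\[
\log Z_{M'}(e^{\beta\mu})\ge(1+c_2\beta)\vol(M')
\]
and
\[
\int\big(H_{M'}(\xi)-\mu|\xi|\big)\,\gamma^0_{M'}(d\xi)\le-c_2\vol(M').
\]
\end{lemma}

\begin{proof}
Put $\rho_0=|\xi_0|/\vol(M)$ and $Z=Z_{M'}(e^{\beta\mu})$. The configurations of Lemma \ref{gap} have $N=\rho_0\vol(M')$ points and form a set of $\lambda_{M'}$-measure $v(\varepsilon)^N$. On this set $H_{M'}(\xi)-\mu|\xi|\le-\delta N$. Hence
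\[
\log Z\ge\rho_0\big(\beta\delta+\log v(\varepsilon)\big)\vol(M'),
\]
which gives the first inequality with $c_2=\rho_0\delta/2$ and $\beta_0$ large. The total mass of $\lambda_{M'}$ is $e^{\vol(M')}$, so
\[
\int e^{\beta(H_{M'}(\xi)-\mu|\xi|)}\,\gamma^0_{M'}(d\xi)\le\frac{e^{\vol(M')}}Z\le e^{-c_2\beta\vol(M')}.
\]
The second inequality follows by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bounds on $B$ are in Lemma \ref{superstable}.

\medskip
$\bullet$ Proof of a). Let $z\le z_*/4$, and let $f:X\to[0,2]$ be a Borel function equal to $1$ outside a bounded Borel set $\Lambda$. By (\ref{mayer}),
\begin{equation}\label{generating}
\log\int\prod_{x\in\xi}f(x)\,\gamma^0_{D_j}(d\xi)=\sum_{m\ge1}\frac{z^m}{m!}\int_{D_j^m}U_m\Big(\prod_{i=1}^mf(x_i)-1\Big)dx_1\cdots dx_m .
\end{equation}
The bracket vanishes unless some $x_i$ lies in $\Lambda$, and its modulus is at most $2^m$. By (\ref{mayer-bound}) with $t=2z$, the series of absolute values, with $X$ in place of $D_j$, is at most $4ze^{\beta B}\vol(\Lambda)$.

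Take $f=2$ on $\Lambda$. Jensen's inequality shows that $\gamma^0_{D_j}$ has intensity at most $4ze^{\beta B}/\log2\le6ze^{\beta B}$. By Lemma \ref{limits}, a subsequence converges locally to a Gibbs measure $P^{\rm gas}$ with the same bound.

Now take $0\le f\le1$. By dominated convergence, $\log\int\prod_{x\in\omega}f(x)\,dP^{\rm gas}$ equals the right side of (\ref{generating}) with $X$ in place of $D_j$. This quantity does not change when $f$ is composed with an isometry. These integrals determine the measure, so $P^{\rm gas}$ is $G$-invariant.

\medskip
$\bullet$ Proof of b). Let $\delta$, $M$, $c_2$ and $\beta_0$ be as in Lemmas \ref{gap} and \ref{lower}. Let $M_j$ be finite covers of $M$ with $\inj(M_j)\to+\infty$. Put $P_j=P_{M_j}$ and $\rho_j=\rho(P_j)$, and let $e_j$ be the expectation of $H_{M_j}/\vol(M_j)$ under $\gamma^0_{M_j}$. By (\ref{ss}) and Lemma \ref{lower},
\begin{equation}\label{moments}
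c_0\int|\omega\cap D_a|^q\,dP_j-C_0\rho_j\le e_j\le\mu\rho_j-c_2\le-c_2 .
\end{equation}
This gives $\rho_j\ge\rho_*:=c_2/C_0$. By Jensen's inequality it also gives $c_0(v(a)\rho_j)^q\le C_0\rho_j$, so the $\rho_j$ are bounded. By Lemma \ref{limits} we may assume that $P_j$ converges locally to a Gibbs measure $P^{\rm cond}$. This measure is $G$-invariant because each $P_j$ is.

By (\ref{moments}) and invariance, for each $L$ the $q$-th moment of $|\omega\cap D_L|$ is bounded uniformly in $j$. Since $q>2$, the convergence of integrals extends to local functions bounded by a multiple of $1+|\omega\cap D_L|^2$. In particular $\rho(P^{\rm cond})=\lim\rho_j\ge\rho_*$.

For $L>r_0$, define $e^L(P)$ like $e(P)$, with the bounded potential $\min\{\varphi,L\}1_{(0,L)}$ in place of $\varphi$. Then $e^L(P_j)\to e^L(P^{\rm cond})$. When $\inj(M_j)>L$, (\ref{tail}) and the moment bound give $e^L(P_j)\le e_j+C\theta_L$. Hence
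\[
e^L(P^{\rm cond})\le\mu\,\rho(P^{\rm cond})-c_2+C\theta_L .
\]
By (\ref{tail}) again, the contribution of the negative part of the potential to $e^L(P^{\rm cond})$ is bounded uniformly in $L$. Applying monotone convergence to the positive and negative parts separately, we find that $e(P^{\rm cond})$ exists, is finite, and satisfies
\[
e(P^{\rm cond})\le\mu\,\rho(P^{\rm cond})-c_2<-B\,\rho(P^{\rm cond}).
\]

\medskip
$\bullet$ Proof of c). Since $\mu>-B$, some finite set $A$ has $H(A)-\mu|A|<0$. By upper semi-continuity there are $\varepsilon',\theta>0$ such that the balls $D(x,\varepsilon')$, $x\in A$, are disjoint and $H(\xi)-\mu|\xi|\le-\theta$ whenever $\xi$ has one point in each of them. Let $D_R$ contain these balls. If $\omega$ has no point in $D_{R+r_0}\setminus D_R$, the field (\ref{field}) is non-positive on $D_R$. The conditional probability that $\omega\cap D_R$ is empty is then at most $v(\varepsilon')^{-|A|}e^{-\beta\theta}$. For large $\beta$, every Gibbs measure therefore puts a point in $D_{R+r_0}$ with probability at least $1/2$. We may take $\rho_\mu=1/(2v(R+r_0))$.
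\end{proof}

\begin{proof}[Proof of Theorem \ref{pressure}]
Let $M$ be as in Lemma \ref{gap} and put $p_j=\log Z_{M_j}/\vol(M_j)$. By (\ref{ss}), $Z_{M_j}$ is an entire function and
\begin{equation}\label{entire}
|Z_{M_j}(z)|\le\exp\big(|z|e^{\beta C_0}\vol(M_j)\big).
\end{equation}
On $(0,+\infty)$ the functions $p_j$ are non-negative, locally uniformly bounded and convex in $\log z$. So a subsequence converges pointwise, and every such limit $p$ is continuous. Fix such a subsequence.

Put $z_1=e^{-\beta C_0-1}/I(\beta)\le z_*$. By \S\ref{sub-mayer} with $B_Y=C_0$, for $0<z<z_1$ we have
\[
p_j(z)=\sum_{m\ge1}b_{m,j}z^m,\qquad b_{m,j}=\frac1{m!\vol(M_j)}\int_{M_j^m}U_m,
\]
and (\ref{mayer-bound}) dominates these series uniformly in $j$.

We check that $b_{m,j}\to b_m$. This is trivial for $m=1$. For $m\ge2$, put $L_j=\inj(M_j)/2$ and fix $x_1$. The integral of $U_m$ over $x_2,\dots,x_m\in D(x_1,L_j)$ is the same in $M_j$ as in $X$. Outside this region, every tree on $\{1,\dots,m\}$ has an edge of length at least $L_j/m$. By Theorem \ref{PY} and (\ref{dirichlet}), the rest of the integral is bounded, in both spaces, by
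\[
e^{\beta C_0m}m^{m-1}I(\beta)^{m-2}\int_{X\setminus D_{L_j/m}}\big(1-e^{-\beta|\varphi(d(o,y))|}\big)dy ,
\]
which tends to zero. Hence $p=p_0$ on $(0,z_1)$.

Put $z_2=e^{-\beta(B+\delta)}$. As $I(\beta)\le C(1+\beta)$, we have $z_2\le z_*/4$ for large $\beta$. For large $\beta$, (\ref{mayer-bound}) then gives $p_0(z_2)\le2e^{-\beta\delta}<1$, whereas $p(z_2)>1$ by Lemma \ref{lower}. Therefore
\[
z_c=\sup\{z<z_*:p=p_0\text{ on }(0,z]\}
\]
lies in $[z_1,z_2]$, and $1)$ holds by continuity. If $p$ were analytic at $z_c$, it would agree with the analytic function $p_0$ near $z_c$, contrary to the definition of $z_c$. This proves $2)$.

For $3)$ we use the argument of Yang and Lee \cite{Yang-Lee}. Suppose that infinitely many $Z_{M_j}$ have no zero in some disc centred at $z_c$. The corresponding $p_j$ extend holomorphically to this disc. They are bounded at $z_c$, and their real parts are bounded above by (\ref{entire}). They thus have a subsequence with a holomorphic limit, which contradicts $2)$.
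\end{proof}

\begin{proof}[Proof of Corollary \ref{coexistence}]
For large $\beta$ we have $e^{-\beta\delta'}\le1/(4eI(\beta))$ and $6e^{-\beta\delta'}<\rho_*$. Parts a) and b) of Theorem \ref{main} then both apply to every $\mu\in[-B-\delta,-B-\delta']$, and $\rho(P^{\rm gas})<\rho(P^{\rm cond})$.

Suppose that $\varphi$ vanishes on $[R,+\infty)$ and that all components are finite $P^{\rm cond}$-almost surely. Let each particle $x$ share the amount $\frac12\sum_{y\ne x}\varphi(d(x,y))$ equally among the particles of its component $\xi$. Each of these receives in total $H(\xi)/|\xi|\ge-B$. The amounts are integrable, by the proof of b). The mass transport principle for the unimodular group $G$ \cite{Benjamini-Schramm} gives $e(P^{\rm cond})\ge-B\rho(P^{\rm cond})$, which contradicts b).
\end{proof}

\appendix
\section{}

The first theorem is the tree-graph inequality of \cite{PY}, in the combinatorial form given in \cite{Ueltschi}. The value $+\infty$ is obtained by passing to the limit.

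\begin{theorem}\textnormal{\textbf{(Procacci--Yuhjtman)}}\label{PY}
Let $b\ge0$, and let $u_{ij}\in\R\cup\{+\infty\}$, $1\le i<j\le m$, satisfy $\sum_{\{i,j\}\subset J}u_{ij}\ge-b|J|$ for every $J\subset\{1,\dots,m\}$. Then
\[
\Big|\sum_{\mathcal G}\prod_{\{i,j\}\in\mathcal G}(e^{-u_{ij}}-1)\Big|\le e^{bm}\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}(1-e^{-|u_{ij}|}),
\]
where $\mathcal G$ runs over the connected graphs and $\mathcal T$ over the trees on $\{1,\dots,m\}$.
\end{theorem}

The second is proved in \cite{BE}.

\begin{theorem}\textnormal{\textbf{(Benjamini--Eldan)}}\label{BE}
There is a constant $C$ such that the convex hull of any $N$ points of $X$ has volume at most $CN$.
\end{theorem}

The third is a special case of the separability of geometrically finite subgroups in standard arithmetic lattices \cite{BHW}. For $n=2$ it is due to Scott \cite{Scott}.

\begin{theorem}\textnormal{\textbf{(Bergeron--Haglund--Wise)}}\label{BHW}
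Let $\Gamma$ be a torsion-free subgroup of finite index in the cocompact arithmetic lattice of $G$ defined by the form $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$ over $\Z[\sqrt2]$. Let $\Delta\subset\Gamma$ be a convex cocompact subgroup and let $\Phi\subset\Gamma\setminus\Delta$ be finite. Then some subgroup of finite index in $\Gamma$ contains $\Delta$ and is disjoint from $\Phi$.
\end{theorem}

\end{document}
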